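\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{definition}{Definition}
\newtheorem{cond}{Condition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
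\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}

\title{Effective media of plasmonic nanoparticles at resonance: a complete description for the full Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the effective media that dilute arrangements of identical plasmonic nanoparticles generate at a resonance, for the full Maxwell equations in the limit of small loss. Passivity, reciprocity and one sum rule for the amount of metal are the only restrictions. Every dispersive and spatially nonlocal law that obeys them is obtained, with particles of a prescribed shape, by choosing where to put them. We find the exact order of the spacing at which the effective law must be local, and we recover the Maxwell-Garnett formula as a special case. We also compute the low-loss limit of the largest extinction cross-section of a body of given volume and arbitrary geometry.
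\end{abstract}

\noindent{\footnotesize Mathematics Subject Classification (MSC2020): 35Q61, 35B27, 78A45, 78M40.}

\section{Introduction}

This paper asks which optical media can be assembled from plasmonic nanoparticles. A small metallic particle resonates when its permittivity contrast approaches the spectrum of the Neumann-Poincar\'e operator \cite{ADM,AM,ARYZ}. At distance $h$ from a dipolar eigenvalue, its polarizability exceeds its volume by a factor of order $1/h$. A total volume of order $h$ is then enough to change the field at leading order. Ammari, Ruiz, Yu and Zhang \cite{ARYZ} studied how the resonances depend on size, shape and arrangement. For periodic arrangements, in the quasi-static approximation, they justified the Maxwell-Garnett formula in a range of volume fractions that includes this regime. Effective Maxwell systems have also been derived for regular clusters of particles \cite{CS,CGS1}, for plasmonic particles in a chiral host \cite{AWY}, and for arrays of rings and wires \cite{BS,LS}. A recent point-dipole approximation for clusters of dimers is given in \cite{CGS2}. Each of these works starts from a specified type of geometry.

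The converse problem is to describe everything that can be obtained as the geometry varies. Camar-Eddine and Seppecher solved it for static conductivity and elasticity \cite{CES1,CES2}. Milton and Seppecher \cite{MS} proposed the same program for the Maxwell equations. They carried out its first steps formally, at one frequency and with constituents whose moduli are zero or infinite; see also the formal constructions in \cite{Milton}. In photonics the question has been approached through necessary conditions. Passivity and causality give an oscillator representation of scattering operators, with sum rules \cite{ZMM}, and the optical theorem gives bounds on cross-sections \cite{Miller,GSJC,KZM,MCJR}. These arguments do not say whether a response that they allow belongs to any structure.

We have three objectives: (i) to characterize all limits of dilute arrangements of identical resonant particles, with the distribution of the metal prescribed; (ii) to identify the resulting effective Maxwell systems and decide when they are local; (iii) to find the sharp limit to extinction for bodies of arbitrary geometry. For spheres the answer reads as follows. Let the permittivity $\eps_c$ of the metal satisfy $1/(1-\eps_c)=1/3+h\zeta$ with $\Im\zeta>0$, and let the local volume fraction be $h\rho(x)$ with $\rho$ bounded. As $h\to0$, the possible limit equations are exactly
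\begin{equation}\label{eq-intro}
\nabla\times\nabla\times E-k^2\big(E+X(\zeta)E\big)=0,\qquad
X(\zeta)=\int_\R\frac{d\Sigma(t)}{t-\zeta},\qquad \Sigma(\R)\le\rho\, Id,
\end{equation}
where $\Sigma$ is an arbitrary measure whose values are real nonnegative operators on $L^2$. To our knowledge, no such characterization has been published for the Maxwell equations. The results are asymptotic. They concern small loss and a frequency window comparable to the width of the resonance, and we obtain no rate of convergence.

Section \ref{sec-prelim} collects notation and elementary estimates. In section \ref{sec-formulation} we write the scattering problem as a volume integral equation, derive the necessary conditions, and reduce well-spaced arrangements to point dipoles. Section \ref{sec-synthesis} contains the main result, Theorem \ref{thm-main}. The difficulty is that identical particles all have the same resonance and interact through a fixed kernel, and that the sum rule leaves no metal to spare for auxiliary structures. We show that satellites of negligible mass can detune a dipole at will, and that a chain of negligible mass can act as a single rigid oscillator which couples two distant dipoles. In section \ref{sec-effective} we derive the effective equations. If the minimal spacing is comparable to the mean spacing, as is customary in effective medium theory \cite{AZ,CS}, the law is local. If their ratio may tend to zero, however slowly, every law in \eqref{eq-intro} occurs. If the volume may exceed $h$ by a factor tending to infinity, the sum rule disappears too. Section \ref{sec-extinction} treats arbitrary measurable bodies with limiting permittivity below $-1$. For one incident field, the optical theorem turns out to be the only constraint, and this gives a formula for the largest extinction cross-section.

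The construction borrows several ideas. Passing through discrete networks is the strategy of \cite{CES1,CES2,MS}. Producing an interaction by eliminating a strongly detuned mediator is familiar from the simulation of quantum Hamiltonians \cite{OT,CMP}. Thin fibers are a known source of nonlocality \cite{BB}, and chains of nanoparticles were proposed as waveguides in \cite{QLKA}. We also use Lorentz's cancellation of cubic lattice sums and a discrete form of a criterion of Brezis \cite{Brezis} for a function to be constant.

\section{Preliminaries}\label{sec-prelim}

We use the following notation.
\begin{itemize}
\item $\Om\subset\R^3$ is a bounded connected Lipschitz open set, the wave number $k>0$ is fixed, $\C_+=\{\Im\zeta>0\}$, and $\chi(D)$ is the characteristic function of $D$.
\item $\cC=C(\bar\Om)^3$, and $\cM$ is the space of $\C^3$-valued measures on $\bar\Om$ with the total variation norm. The pairing is $\la P,\phi\ra=\int\bar\phi\cdot dP$.
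\item $\cY=H^2(\R^3)^3$ and $\cY'=H^{-2}(\R^3)^3$. Elements of $\cY$ are H\"older continuous of order $1/2$, and the restriction $\cY\to\cC$ is compact.
\item Inner products are linear in the first argument. An operator is \emph{real} if it commutes with complex conjugation. It is \emph{reciprocal} if $(Af,\bar f')=(Af',\bar f)$ for all $f,f'$, and likewise for the pairing $\la\cdot,\cdot\ra$.
\end{itemize}

The outgoing electric field radiated by a polarization $P$ supported in $\bar\Om$ is
\[
\cG P=(k^2+\nabla\nabla\cdot)\Big(\frac{e^{ik|x|}}{4\pi|x|}*P\Big).
\]
It satisfies $\nabla\times\nabla\times\cG P-k^2\cG P=k^2P$. Separating the real and imaginary parts of the kernel gives
\begin{equation}\label{eq-G}
\cG=-\cA+iVV^*,\qquad V\xi(x)=\frac{k^{3/2}}{4\pi}\int_{S^2}e^{ik\theta\cdot x}\xi(\theta)\,d\sigma(\theta),
\end{equation}
where $\xi$ ranges over the space $L^2_T(S^2)$ of tangential fields. Up to a constant factor, $V^*P$ is the far-field pattern of $\cG P$. After multiplication by a real cutoff equal to one near $\bar\Om$, we also regard $V$ as a map into $\cY$. The operator $VV^*$ is real.

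We have $\cA=\Gamma+g_1*$. Here $\Gamma$ is the orthogonal projection of $L^2(\R^3)^3$ onto gradients,
\[
\Gamma=\frac13Id+\mathrm{p.v.}\,g_0*,\qquad g_0(x)=\frac{Id-3\hat x\hat x^T}{4\pi|x|^3},\quad \hat x=\frac{x}{|x|}.
\]
The kernels $g_1$ and $g=g_0+g_1$ are real, symmetric and even, and on bounded sets
\begin{equation}\label{eq-kernel}
|g_1(x)|\le C|x|^{-1},\qquad |\nabla g(x)|\le C|x|^{-4}.
\end{equation}
We write $\Gamma_D$ and $\cA_D$ for the compressions to $L^2(D)^3$. They are real and self-adjoint.

Let $B$ be a bounded open set of class $C^{1,\alpha}$ with $|B|=1$. In $(0,1)$, the spectrum of $\Gamma_B$ consists of the numbers $1/2-\lambda$ with $\lambda$ in the spectrum of the Neumann-Poincar\'e operator of $B$. Those different from $1/2$ are isolated eigenvalues \cite{FP,CDS}. Let $s$ be such an eigenvalue and $\Pi_B$ its spectral projection. Define a real symmetric matrix $0\le W\le Id$ by
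\[
a\cdot Wa=\|\Pi_B\, a\|^2_{L^2(B)},\qquad a\in\R^3.
\]
This is the residue of the polarization tensor of $B$ at $\lambda=1/2-s$.

\begin{cond}\label{cond-bright}
The resonance $s$ is dipolar, that is, $W\ne0$.
\end{cond}

For an ellipsoid, the constant fields along the axes are eigenfunctions of $\Gamma_B$, and the eigenvalues are the depolarization factors. Thus a ball has $s=1/3$ and $W=Id$. For every other $s\in(0,1/2)$ there is a spheroid whose two equal factors are $s$, and then $W$ is the orthogonal projection onto its equatorial plane.

For a Hilbert space $\cH$ with a conjugation, let $\cR(\cH)$ be the set of analytic maps $R:\C_+\to\cL(\cH)$ such that $R(\zeta)$ is reciprocal, $\Im(R(\zeta)f,f)\ge0$, and $\|R(\zeta)\|\le1/\Im\zeta$.

\begin{lem}\label{lem-R}
\begin{enumerate}
\item[(i)] $R\in\cR(\cH)$ if and only if $R(\zeta)=\int(t-\zeta)^{-1}d\Sigma(t)$ for a measure $\Sigma$ with real nonnegative operator values and $\Sigma(\R)\le Id$. In that case $R(\zeta)=Y^*(L-\zeta)^{-1}Y$, where $L$ is self-adjoint in another Hilbert space and $\|Y\|\le1$.
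\item[(ii)] If $A$ is bounded, real and self-adjoint, then $R\mapsto R'=R(Id+AR)^{-1}$ is a bijection of $\cR(\cH)$, and $R-R'=RAR'=R'AR$.
\item[(iii)] Let $R_0$ be reciprocal and suppose that $\|R_0f\|^2\le\Im(R_0f,f)$ for all $f$, or equivalently that $\|Id+2iR_0\|\le1$. Then $R_0=R(i)$ for some $R\in\cR(\cH)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) consists of the theorems of Nevanlinna and Naimark \cite{AG}; by Stieltjes inversion, $R$ is reciprocal exactly when $\Sigma$ is real.

For (ii), put $R'=Y^*(L+YAY^*-\zeta)^{-1}Y$. The resolvent identity gives $R-R'=RAR'=R'AR$. Hence $R'=R(Id+AR)^{-1}=(Id+RA)^{-1}R$, which is reciprocal. The inverse map corresponds to $-A$.

For (iii), note that
\[
Id-(\zeta-i)R_0=\frac1{2i}\big((\zeta+i)Id-(\zeta-i)(Id+2iR_0)\big)
\]
is invertible for $\zeta\in\C_+$. Set $R(\zeta)=R_0(Id-(\zeta-i)R_0)^{-1}$. If $f'=f-(\zeta-i)R_0f$, then $R(\zeta)f'=R_0f$ and $\Im(R_0f,f')\ge\Im\zeta\,\|R_0f\|^2$. This gives both the sign condition and the norm bound.
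\end{proof}

The next lemma provides three ways of simplifying a self-adjoint operator.

\begin{lem}\label{lem-res}
Fix $\zeta\in\C_+$. Below, $H,H',L,A$ are bounded and self-adjoint.
\begin{enumerate}
\item[(i)] Let $U,J,J'$ be bounded operators such that $H'U-UH$, $U^*U-Id$ and $J'-UJ$ have norm at most $\eta\le1$. Then
\[
\|J'^*(H'-\zeta)^{-1}J'-J^*(H-\zeta)^{-1}J\|\le C\eta,
\]
where $C$ depends only on upper bounds for $\|J\|$ and $1/\Im\zeta$.
\item[(ii)] Let $\Pi$ be an orthogonal projection with $L\Pi=0$ and $\|Lv\|\ge\gamma\|v-\Pi v\|$ for all $v$. Then
\[
\|(L+A-\zeta)^{-1}-(\Pi A\Pi-\zeta)^{-1}\Pi\|\le\frac1\gamma\Big(1+\frac{\|A\|+|\zeta|}{\Im\zeta}\Big)^2.
\]
\item[(iii)] In finite dimension, let $\Lambda\to+\infty$, $b_\Lambda\to b$ and $G_\Lambda\to G$, where all matrices are real, $G_\Lambda$ is symmetric and $G$ is invertible. Then
\[
\begin{pmatrix}H-\zeta&\sqrt\Lambda\, b_\Lambda\\ \sqrt\Lambda\, b_\Lambda^T&\Lambda G_\Lambda-\zeta\end{pmatrix}^{-1}\longrightarrow
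\begin{pmatrix}(H-bG^{-1}b^T-\zeta)^{-1}&0\\0&0\end{pmatrix}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from
\[
(H'-\zeta)^{-1}U-U(H-\zeta)^{-1}=(H'-\zeta)^{-1}(UH-H'U)(H-\zeta)^{-1}.
\]
For (ii), let $v=(L+A-\zeta)^{-1}f$, so that $\|v\|\le\|f\|/\Im\zeta$. The equation $Lv=f-(A-\zeta)v$ bounds $v-\Pi v$, and $(\Pi A\Pi-\zeta)\Pi v=\Pi f-\Pi A(v-\Pi v)$ gives the estimate. For (iii), multiply the matrix on both sides by $\diag(Id,\Lambda^{-1/2})$. The product converges to a matrix whose Schur complement is the invertible matrix $H-bG^{-1}b^T-\zeta$.
\end{proof}

Let $\cZ_n$ consist of $n$ points of $\Z^3$ closest to the origin, with ties broken arbitrarily. For large $n$ it lies in the ball of radius $n^{1/3}$.

\begin{lem}\label{lem-sums}
\begin{enumerate}
\item[(i)] Let the points $x_j\in\Om$ have mutual distances at least $d$. Then
\[
\sum_{j\ne i}|x_i-x_j|^{-4}\le Cd^{-4},\qquad \sum_{0<|x_j-x_i|\le r}|x_i-x_j|^{-a}\le Cd^{-3}r^{3-a}\quad(a=1,2).
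\]
The block matrix with entries $g(x_i-x_j)$ for $i\neq j$ and zero diagonal has norm at most $Cd^{-3}$ on $\ell^2$.
\item[(ii)] The sums $\sigma_n(z)=\sum_{z'\in\cZ_n\setminus\{z\}}g_0(z-z')$, $z\in\cZ_n$, are bounded uniformly in $z$ and $n$, and $n^{-1}\sum_{z\in\cZ_n}|\sigma_n(z)|^2\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The scalar sums are estimated by comparison with integrals. Consider the balls of radius $d/2$ about the $x_j$, and let $v$ be their common volume. By the mean value property, the compression of $\Gamma$ to fields that are constant on each ball and zero elsewhere has diagonal blocks $Id/3$ and off-diagonal blocks $v\,g_0(x_i-x_j)$. Since $\|\Gamma\|=1$, the matrix bound holds for $g_0$. For $g_1$ it follows from \eqref{eq-kernel} and Schur's test.

(ii) Let $r_n=\max_{\cZ_n}|z|$ and $a=r_n-|z|$. It suffices to show $|\sigma_n(z)|\le C/(1+a)$. The values of $\sigma_n$ at lattice points a bounded distance apart differ by a bounded amount, because $|\nabla g_0|$ is summable at infinity. We may therefore assume $a\ge8$. The terms with $|z'-z|\le a/2$ cancel by cubic symmetry. The integral of $g_0(z-y)$ over $N=\{|y|<r_n,\ |y-z|>a/2\}$ also vanishes, since $\Gamma$ maps a constant field on a ball to one third of that field inside the ball. Now replace each remaining lattice point by the unit cube around it. The sum and the integral differ by at most
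\[
C\int_{|x|>a/4}|x|^{-4}dx+C\int_{\mathrm{dist}(y,\partial N)\le1}|y-z|^{-3}dy\le\frac Ca .
\]
For the second integral we used that its domain is at distance at least $a/4$ from $z$, and meets the ball of radius $t$ about $z$ in a set of volume at most $Ct^2$.
\end{proof}

\section{Volume integral formulation of the scattering problem}\label{sec-formulation}

The metal occupies a measurable set $D\subset\Om$. The background has permittivity one, and the permeability is one everywhere. We parametrize the permittivity of the metal by
\begin{equation}\label{eq-eps}
\frac1{1-\eps_c}=s+h\zeta,\qquad \zeta\in\C_+,\quad h\to0^+.
\end{equation}
For an incident field $\phi=E^i$, the total field is $E=\phi+\cG P$ with $P=(\eps_c-1)\chi(D)E$. By \eqref{eq-G}, the Maxwell scattering problem is therefore equivalent to
\begin{equation}\label{eq-LS}
(\cA_D-s-h\zeta)P=\phi+iVV^*P\quad\text{in }D.
\end{equation}
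We consider this equation for every $\phi\in\cC$. Define the \emph{response} of $D$ by
\begin{equation}\label{eq-K}
K_D(\zeta)=J_D^*(H_D-\zeta)^{-1}J_D:\cC\to\cM,\qquad H_D=\frac{\cA_D-s}{h},\quad J_D\phi=h^{-1/2}\phi|_D .
\end{equation}
It is reciprocal, $\Im\la K_D\phi,\phi\ra\ge0$, and
\begin{equation}\label{eq-Kbound}
|\la K_D(\zeta)\phi,\psi\ra|\le\frac{\|\phi\|_{L^2(D)}\|\psi\|_{L^2(D)}}{h\,\Im\zeta}.
\end{equation}
With $K=K_D$, equation \eqref{eq-LS} reads
\begin{equation}\label{eq-PK}
P=K(\phi+iVV^*P).
\end{equation}
Whenever $\Im\la K\phi,\phi\ra\ge0$ for all $\phi$, the real part of $Id-iV^*KV$ is at least $Id$. Hence \eqref{eq-PK} has the unique solution $P=T\phi$, where
\begin{equation}\label{eq-T}
T=K+iKV(Id-iV^*KV)^{-1}V^*K.
\end{equation}
For $K=K_D$ we call $T=T_D$ the scattering operator of $D$. Pairing \eqref{eq-LS} with $P$ yields the optical theorem
\begin{equation}\label{eq-optical}
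\Im\la P,\phi\ra=h\,\Im\zeta\int_D|P|^2dx+\|V^*P\|^2 .
\end{equation}

Suppose that analytic maps $K_n$ satisfy $\|K_n(\zeta)\|_{\cL(\cC,\cM)}\le C/\Im\zeta$, as the responses do when $|D|=O(h)$. We write $K_n\to K$ if $\la K_n(\zeta)\phi,\psi\ra\to\la K(\zeta)\phi,\psi\ra$ for all $\phi,\psi\in\cC$ and $\zeta\in\C_+$. By Montel's theorem, a convergent subsequence always exists. Since $\cY\to\cC$ is compact with dense range, Vitali's theorem shows that $K_n\to K$ is equivalent to
\begin{equation}\label{eq-metric}
\sup_{|\zeta-i|\le1/2}\|K_n(\zeta)-K(\zeta)\|_{\cL(\cY,\cY')}\to0 .
\end{equation}

\begin{lem}\label{lem-fields}
If $|D_h|=O(h)$ and $K_{D_h}\to K$, then $P_h=T_{D_h}\phi$ converges weakly-$*$ in $\cM$ to the solution $P$ of \eqref{eq-PK}. The scattered fields converge to $\cG P$ as distributions in $\R^3$ and locally uniformly outside $\bar\Om$, and the far-field patterns converge.
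\end{lem}
\begin{proof}
As $V$ is compact into $\cC$, both $V^*K_{D_h}V$ and $V^*K_{D_h}\phi$ converge in norm. We can therefore pass to the limit in \eqref{eq-T}. The other assertions follow from the convergence of $P_h$.
\end{proof}

\begin{rmk}
For the Drude law $\eps_c=1-\omega_p^2/(\omega^2+i\gamma\omega)$ at the frequency $\omega=\omega_p\sqrt s+\gamma\tau/2$, formula \eqref{eq-eps} holds with $h=\gamma\sqrt s/\omega_p$ and $\zeta=\tau+i+O(h)$. Thus $\Re\zeta$ measures frequency on the scale of the line width. In this window $k$ varies by $O(h)$, which changes the kernel of $\cG$ by $O(h/|x|)$. On $L^2(D)^3$ this change has norm $O(h|D|^{2/3})=o(h)$ when $|D|=O(h)$. Freezing $k$ therefore does not affect the limit.
\end{rmk}

\subsection{Dilute arrangements and the sum rule}

Fix a nonempty closed set $\cO\subset SO(3)$ of permitted orientations. The choice $\cO=\{Id\}$ allows only translations. For $O\in\cO$ put $w_O=OW^{1/2}O^T$, and let $F_O\subset\C^3$ be its range. We abbreviate $w_{O_j}$ and $F_{O_j}$ to $w_j$ and $F_j$. The particle size $\delta=\delta(h)>0$ is prescribed.

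\begin{cond}\label{cond-size}
$\delta^2/h\to0$ as $h\to0$.
\end{cond}

This means that the size-dependent shift of the resonance found in \cite{ARYZ} is smaller than the line width; see Remark \ref{rmk-size} for larger particles. Both conditions are assumed from now on. An \emph{arrangement} is a finite disjoint union
\[
D=\bigcup_jD_j\subset\Om,\qquad D_j=x_j+\delta O_jB,\quad x_j\in\Om,\quad O_j\in\cO.
\]
Its \emph{spacing} is $d=\min_{i\ne j}|x_i-x_j|$. A family of arrangements is \emph{dilute} if $\delta/d\to0$. We call $\nu=\delta^3/h$ the \emph{mass} of a particle, and record the distribution of metal and orientations by the measure
\[
\varrho_D=\nu\sum_j\delta_{(x_j,O_j)}\quad\text{on }\bar\Om\times\cO .
\]
When $|D|$ is of order $h$, the mean spacing is of order $\nu^{1/3}$, and $\nu\to0$.

\begin{definition}\label{def-adm}
For a finite nonnegative measure $\varrho$ on $\bar\Om\times\cO$, put $\|\phi\|_\varrho^2=\int|w_O\phi(x)|^2d\varrho(x,O)$. An analytic map $K:\C_+\to\cL(\cC,\cM)$ is \emph{admissible for $\varrho$} if its values are reciprocal and
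\[
\Im\la K(\zeta)\phi,\phi\ra\ge0,\qquad |\la K(\zeta)\phi,\psi\ra|\le\frac{\|\phi\|_\varrho\|\psi\|_\varrho}{\Im\zeta}.
\]
\end{definition}

Define $\iota:\cC\to L^2(\varrho)^3$ by $\iota\phi(x,O)=w_O\phi(x)$. Admissibility is equivalent to
\begin{equation}\label{eq-iota}
K=\iota^*R\,\iota\quad\text{for some }R\in\cR(L^2(\varrho)^3).
\end{equation}
Indeed, $K$ determines $R$ on the closure of the range of $\iota$, and we extend it by zero. By Lemma \ref{lem-R}(i), the admissible maps are thus those of the form $\int(t-\zeta)^{-1}d\Sigma(t)$, with $\Sigma$ real and nonnegative, that satisfy the \emph{sum rule} $\la\Sigma(\R)\phi,\phi\ra\le\|\phi\|_\varrho^2$.

To separate the particles from their interactions, let $\Gamma^\circ=\bigoplus_j\Gamma_{D_j}$ and let $\Pi=\bigoplus_j\Pi_j$ be its spectral projection at $s$. By scale invariance there is $\gamma_B>0$ such that
\begin{equation}\label{eq-gap}
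\|(\Gamma^\circ-s)v\|\ge\gamma_B\|v-\Pi v\|.
\end{equation}
The map $I_ja=\delta^{-3/2}\chi(D_j)a$ is an isometry from $\C^3$ into $L^2(D_j)^3$, and $I_j^*\Pi_jI_j=w_j^2$. Hence $\Pi_jI_j=U_jw_j$ for an isometry $U_j:F_j\to L^2(D_j)^3$. When $\delta/d$ is small,
\begin{equation}\label{eq-split}
\cA_D=\Gamma^\circ+\cD+\cE,\qquad \cD=\delta^3\sum_{i\ne j}I_i\,g(x_i-x_j)I_j^*,
\end{equation}
with
\begin{equation}\label{eq-splitbound}
\|\cD\|\le C(\delta/d)^3,\qquad\|\cE\|\le C\big(\delta^2+(\delta/d)^4\big).
\end{equation}
Indeed, the kernel of $\cE$ is $g_1(x-y)$ on $D_j\times D_j$ and is $O(\delta|x_i-x_j|^{-4})$ on $D_i\times D_j$ for $i\ne j$. So \eqref{eq-splitbound} follows from Lemma \ref{lem-sums}(i) and Schur's test.

\begin{prop}\label{prop-nec}
If dilute arrangements satisfy $\varrho_{D_h}\to\varrho$ weakly and $K_{D_h}\to K$ along a sequence $h\to0$, then $K$ is admissible for $\varrho$.
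\end{prop}
\begin{proof}
Only the last bound in Definition \ref{def-adm} needs an argument. If $v=(H_D-\zeta)^{-1}f$ with $\zeta\notin\R$, then $(\Gamma^\circ-s)v=hf+h\zeta v-(\cD+\cE)v$. By \eqref{eq-gap} and \eqref{eq-splitbound}, $\|(Id-\Pi)(H_D-\zeta)^{-1}\|\to0$. Using this for $\zeta$ and $\bar\zeta$, we find
\[
\la K_D(\zeta)\phi,\psi\ra=\big((H_D-\zeta)^{-1}\Pi J_D\phi,\Pi J_D\psi\big)+o(1).
\]
By uniform continuity of $\phi$,
\begin{equation}\label{eq-PiJ}
\Pi J_D\phi=\sum_j\sqrt\nu\,U_jw_j\phi(x_j)+o(1)\quad\text{in }L^2(D)^3 .
\end{equation}
Thus $\|\Pi J_D\phi\|\to\|\phi\|_\varrho$, and the bound follows.
\end{proof}

\subsection{Reduction to point dipoles}

\begin{definition}
A \emph{network} consists of finitely many distinct sites $x_j\in\Om$, with orientations $O_j\in\cO$ and masses $m_j>0$, and a real symmetric matrix $S$ on $\cF=\bigoplus_jF_j$. We associate with it
\[
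H=H^0+S,\qquad H^0_{ij}=\sqrt{m_im_j}\,w_i\,g(x_i-x_j)\,w_j\ \ (i\ne j),\qquad H^0_{jj}=0,
\]
\[
(J\phi)_j=\sqrt{m_j}\,w_j\phi(x_j),\qquad \varrho=\sum_jm_j\delta_{(x_j,O_j)},\qquad K(\zeta)=J^*(H-\zeta)^{-1}J .
\]
\end{definition}

The network of an arrangement has its sites at the points $x_j$, all masses equal to $\nu$, and $S=0$. Other networks have no direct physical meaning.

\begin{prop}\label{prop-dipole}
Fix $c>0$. For arrangements with spacing $d\ge c\nu^{1/3}$, the difference between $K_D$ and the response of the network of $D$ tends to zero as $h\to0$.
\end{prop}
\begin{proof}
The total mass is bounded, and $(\delta/d)^3\le h/c^3$. By \eqref{eq-splitbound} and Condition \ref{cond-size}, $\cD/h$ is bounded and $\cE/h\to0$. Apply Lemma \ref{lem-res}(ii) with $L=(\Gamma^\circ-s)/h$, $A=\cD/h$ and $\gamma=\gamma_B/h$. With $U=\bigoplus_jU_j$ we have $\Pi A\Pi=UH^0U^*$, and therefore
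\[
(H_D-\zeta)^{-1}=(UH^0U^*-\zeta)^{-1}\Pi+o(1).
\]
Since $U$ is an isometry, \eqref{eq-PiJ} completes the proof.
\end{proof}

\section{Synthesis of all admissible responses}\label{sec-synthesis}

We measure the distance between two pairs $(\varrho,K)$ by adding the quantity in \eqref{eq-metric} to a metric for weak convergence of measures. All pairs below satisfy $\|K(\zeta)\|\le\varrho(\bar\Om\times\cO)/\Im\zeta$.

\begin{definition}
A pair $(\varrho,K)$ is \emph{attainable} if for every $\eta>0$ there is $c>0$ with the following property: for all small $h$, some arrangement $D$ with spacing at least $c\nu^{1/3}$ has $(\varrho_D,K_D)$ within distance $\eta$ of $(\varrho,K)$. A network is attainable if its pair is.
\end{definition}

A limit of attainable pairs is attainable. This allows us to take the limits below one after another, with no uniformity between them.

\subsection{Detuning a site}

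We first show that, for the static kernel $g_0$, a small cluster of equal dipoles can imitate one dipole with an arbitrary detuning matrix.

\begin{lem}\label{lem-cluster}
Let $w=w_O$ and $F=F_O$ for some $O\in\cO$. Let $S$ be real and symmetric on $F$, and let $\eta>0$. For every sufficiently large $n$ there are distinct points $y_1,\dots,y_n$ with $|y_a|<\eta$ and a linear map $U:F\to F^n$ such that
\[
\|U-U_0\|\le\eta,\qquad\|H^{\rm st}U-US\|\le\eta .
\]
Here $U_0v=n^{-1/2}(v,\dots,v)$, $H^{\rm st}_{ab}=n^{-1}wg_0(y_a-y_b)w$ for $a\ne b$, and $H^{\rm st}_{aa}=0$.
\end{lem}
\begin{proof}
In this proof a \emph{cluster} is a finite set of distinct points $y_a$ with $|y_a|<\eta/2$, masses $m_a>0$, and real symmetric matrices $S_a$ on $F$. Its matrix $H$ has blocks $H_{aa}=S_a$ and $H_{ab}=\sqrt{m_am_b}\,wg_0(y_a-y_b)w$. With $U_0v=(\sqrt{m_a}\,v)_a$, its \emph{signature} is
\[
\Big(\sum_am_a,\ N\Big),\qquad N=U_0^*(H-i)^{-1}U_0 .
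\]
Let $\mathcal S$ be the closure of the set of signatures of clusters in which every $S_a$ is zero.

\emph{Step 1: $\mathcal S$ contains the signature of every cluster with $S_a=wZ_aw$ and $\Tr Z_a=0$.}
For a unit vector $e\in\R^3$, consider $t(e)=wg_0(e)w$ on $F$. It is invertible unless the projection of $e$ onto $F$ has length $1/\sqrt3$, hence for a dense set of $e$. Suppose first that each $S_a$ is a finite sum of terms $-c\,t(e)$ with $c>0$ and $t(e)$ invertible. We use induction on the total number of terms.

Remove a term $-c\,t(e)$ from $S_1$, say, and define $\theta>0$ by $2m_1\theta^3=c$. For small $r$, add two points of mass $r$, with zero diagonal blocks, at $y_1+re$ and $y_1+(r+\theta r^2)e$. The induction hypothesis applies to this cluster. Put $\Lambda=\theta^{-3}r^{-5}$. The two new points contribute the block
\[
\Lambda\begin{pmatrix}0&t(e)\\t(e)&0\end{pmatrix}.
\]
Each is coupled to $y_1$ by $\sqrt\Lambda\,\big(\sqrt{m_1\theta^3}\,t(e)+o(1)\big)$ and to the other points by $O(\sqrt r)$. By Lemma \ref{lem-res}(iii), as $r\to0$ they disappear and add $-2m_1\theta^3t(e)=-c\,t(e)$ to the block of $y_1$. This completes the induction.

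If a symmetric traceless matrix $Z$ has eigenvalues $z_l$ and orthonormal eigenvectors $e_l$, then for every constant $c$
\[
Z=-\frac{4\pi}3\sum_{l=1}^3(z_l+c)\,g_0(e_l).
\]
Taking $c$ large and perturbing the $e_l$, we see that $wZw$ is a limit of sums of the kind just treated.

\emph{Step 2: $(1,(S-i)^{-1})\in\mathcal S$.}
This is the signature of one point of mass one with block $S$. If $\dim F\le2$, then $S=wZw$ with $Z$ traceless, since the trace can be corrected on $F^\perp$. Step 1 then applies.

Let $\dim F=3$ and $e=(1,0,0)^T$. Take a point of mass one at the origin with block $wZ_1w$, where $\Tr Z_1=0$. Add a point of mass $r$ at $re$ with block $r^{-5}wZ_2w$, where $Z_2=c^{-1}\diag(1,1,-2)$ and $c\neq0$. Step 1 applies to this cluster, and the coupling is $r^{-5/2}t(e)$. By Lemma \ref{lem-res}(iii), the limit as $r\to0$ is one point with block
\[
w\big(Z_1-g_0(e)Z_2^{-1}g_0(e)\big)w=w\Big(Z_1-\frac{c}{16\pi^2}\diag(4,1,-\tfrac12)\Big)w .
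\]
The matrix in parentheses can be any symmetric matrix with nonzero trace. Together with Step 1, this covers every $S$.

\emph{Step 3: equal masses.}
Multiplying all masses by $\lambda$ and all positions by $\lambda^{1/3}$ leaves $H$ unchanged. By Step 2 we may therefore choose points $y_a$ with $|y_a|<3\eta/4$, zero diagonal blocks and total mass exactly one, for which $N$ is as close to $(S-i)^{-1}$ as we wish. Choose integers $n_a$ with $\sum n_a=n$ and $n_a/n\to m_a$. For small $r$, replace $y_a$ by the points $y_a+rn_a^{-1/3}\cZ_{n_a}$, each of mass $1/n$. Let $H^{\rm st}$ be the new matrix, and let $U_1$ be the isometry that gives the value $n_a^{-1/2}v_a$ to every point of the $a$-th group. At the point of that group indexed by $z\in\cZ_{n_a}$,
\[
(H^{\rm st}U_1v)_{a,z}=n_a^{-1/2}\Big(\frac{n_a}{nr^3}\,w\sigma_{n_a}(z)wv_a+\sum_{b\ne a}\frac{\sqrt{n_an_b}}n\big(wg_0(y_a-y_b)w+O(r)\big)v_b\Big).
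\]
Lemma \ref{lem-sums}(ii) gives $\|H^{\rm st}U_1-U_1H\|\le Cr+o(1)$ as $n\to\infty$. The new $U_0$ differs by $o(1)$ from $U_1$ times the old one. By Lemma \ref{lem-res}(i), the new $N$ is therefore as close to $(S-i)^{-1}$ as we wish, for small $r$ and all large $n$.

\emph{Step 4: the map $U$.}
Put $U=(H^{\rm st}-i)^{-1}U_0(S-i)$. Then $U_0^*U=N(S-i)$ and $U^*U=(S+i)(\Im N)(S-i)$ are both close to $Id$. Hence $(U-U_0)^*(U-U_0)$ is small. Finally, $H^{\rm st}U-US=(U_0-U)(S-i)$.
\end{proof}

For $k>0$ we cannot simply replace a site by such a cluster. A mass of order one confined to a ball of radius $r$ suffers a retardation shift of order $k^2/r$, which diverges and is not uniform in the ball. Instead we fill the ball with many light clusters and tune each one to cancel the shift at its own position.

\begin{lem}\label{lem-diag}
Every network with block diagonal $S$ is attainable.
\end{lem}
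\begin{proof}
Fix $r$ so small that the closed balls of radius $2r$ about the sites are disjoint and contained in $\Om$. For small $m>0$, put $n_j=\lfloor m_j/m\rfloor$ and $X_j=x_j+rn_j^{-1/3}\cZ_{n_j}$. Define a second network, marked by primes, whose sites are the points $z\in X_j$. They have orientation $O_j$, mass $m$, and diagonal blocks
\[
S'_z=S_{jj}-m\sum_{z'\in X_j\setminus\{z\}}w_j\,g(z-z')\,w_j .
\]
Its spacing is at least $c_rm^{1/3}$. By Lemma \ref{lem-sums}, $\|H'^0\|\le C_r$ and $\|S'_z\|\le C_r$, with $c_r$ and $C_r$ independent of $m$. Let $U_1$ be the isometry $(U_1v)_z=n_j^{-1/2}v_j$, $z\in X_j$. The choice of $S'_z$ cancels the interactions within each $X_j$ in $H'U_1$. Thus, as $m\to0$,
\begin{equation}\label{eq-first}
\|H'U_1-U_1H\|\le Cr+o(1),\qquad \|(J'-U_1J)\phi\|\le\big(Cr^{1/2}+o(1)\big)\|\phi\|_{\cY},
\end{equation}
where $C$ does not depend on $r$.

Let $0<\eta<\min(1,c_r/4)$. For each $j$, apply Lemma \ref{lem-cluster} to a finite $\eta$-net in the set of real symmetric matrices on $F_j$ of norm at most $C_r$, using a common value of $n$. We obtain finitely many clusters, independent of $m$. To each $z$ we can assign one of them, with points $y^z_a$, matrix $H^{\rm st}_z$ and map $U_z$, so that
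\[
\|U_z-U_0\|\le\eta,\qquad\|H_z^{\rm st}U_z-U_zS'_z\|\le3\eta .
\]

Now take $m=n\nu$, and place particles at the points $z+m^{1/3}y^z_a$, with orientation $O_j$ for $z\in X_j$. The spacing is at least $c\nu^{1/3}$ with $c$ independent of $h$. Since $\delta=(h\nu)^{1/3}$, this is an arrangement for small $h$. Mark its network by double primes. Put $U_2=\bigoplus_zU_z$, and write $U_0$ also for $\bigoplus_zU_0$. By homogeneity of $g_0$,
\[
H''=\bigoplus_zH_z^{\rm st}+U_0H'^0U_0^*+\cE'' .
\]
Within a cluster, $\cE''$ comes from $g_1$ and has norm $O(m^{2/3})$ for fixed $r$ and $\eta$. Between the clusters at $z$ and $z'$, its entries are bounded by $C(m/n)\,\eta\, m^{1/3}|z-z'|^{-4}$. Schur's test gives $\|\cE''\|\le C_r\eta+o(1)$ as $h\to0$. Since $\|H'^0\|\le C_r$, it follows that
\begin{equation}\label{eq-second}
\|H''U_2-U_2H'\|\le C_r\eta+o(1),\qquad\|(J''-U_2J')\phi\|\le\big(C\eta+o(1)\big)\|\phi\|_{\cY},
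\end{equation}
and $\|U_2^*U_2-Id\|\le3\eta$.

Apply Lemma \ref{lem-res}(i) to \eqref{eq-first} and \eqref{eq-second}, and then Proposition \ref{prop-dipole}. The response of the arrangement is within $Cr^{1/2}+C_r\eta+o(1)$ of $K$. Its measure is obtained from $\varrho$, up to a mass $o(1)$, by displacements of length at most $2r$. It remains to choose first $r$ and then $\eta$ small.
\end{proof}

\subsection{Coupling distant sites}

Along a line the dipole interaction decays like the inverse cube of the distance. For this exponent, a function with finite interaction energy must be constant \cite{Brezis}. We need a discrete version of this fact.

\begin{lem}\label{lem-log}
Let $0<\theta\le1$. There is $c>0$ such that, for all large $n$ and all $\alpha\in\C^n$ with $\sum_q\alpha_q=0$,
\[
n^2\sum_{0<q'-q\le\theta n}\frac{|\alpha_q-\alpha_{q'}|^2}{(q'-q)^3}\ge c\log n\sum_q|\alpha_q|^2 .
\]
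\end{lem}
\begin{proof}
For an integer $1\le l\le\theta n/4$, put $e_l=\sum_{0<q'-q\le4l}|\alpha_q-\alpha_{q'}|^2$. Divide $\{1,\dots,n\}$ into at most $n/l$ consecutive blocks of lengths between $l$ and $2l$. The squared deviations of the $\alpha_q$ from their block means add up to at most $e_l/l$. The squared differences of consecutive block means add up to at most $e_l/l^2$. Hence every block mean is within $(ne_l/l^3)^{1/2}$ of the first one, which we call $\alpha_*$. Therefore
\[
\sum_q|\alpha_q|^2\le\sum_q|\alpha_q-\alpha_*|^2\le\frac{2e_l}l+\frac{2n^2e_l}{l^3}\le\frac{4n^2e_l}{l^3}.
\]
Sum this over the powers of two $l\le\theta n/4$. Their number is at least $c\log n$, and the sum of $l^{-3}$ over those with $4l\ge q'-q$ is at most $C(q'-q)^{-3}$.
\end{proof}

Fix $O_*\in\cO$ and a real unit vector $u\in F_{O_*}$, and put $p=w_{O_*}u\ne0$. A unit vector $e$ is \emph{good} if
\[
\beta(e):=p\cdot g_0(e)p\ne0 .
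\]
Good directions form an open dense subset of the sphere. A closed segment is good if it lies in $\Om$ and has a good direction. If sites $x_i$ and $x_j$ are joined by a good segment of direction $e$, a \emph{link} between them is a symmetric matrix on $\cF$ whose only nonzero blocks are
\[
c\,\big(w_ig_0(e)p\big)\big(w_jg_0(e)p\big)^T,\qquad c\in\R,
\]
in position $(i,j)$ and its transpose in position $(j,i)$.

\begin{lem}\label{lem-link}
Every network in which $S$ is the sum of a block diagonal matrix and finitely many links is attainable.
\end{lem}
\begin{proof}
We use induction on the number of links, starting from Lemma \ref{lem-diag}. With the coefficients of the links fixed, the pair of the network depends continuously on the sites, and good segments stay good under small displacements. We may thus assume that no three sites are collinear.

Consider a link with coefficient $c\ne0$ between $x_1$ and $x_2=x_1+\ell e$, $\ell>0$. Put
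\[
b=\big(\sqrt{m_1}\,w_1g_0(e)p,\ \sqrt{m_2}\,w_2g_0(e)p,\ 0,\dots,0\big)\in\cF,\qquad \sigma=-\sqrt{m_1m_2}/c .
\]
The matrix $S+bb^T/\sigma$ is a block diagonal matrix plus one link fewer. Replace $S$ by it. For small $r>0$, add a chain of $n$ sites with orientation $O_*$ and mass $r/n$ at
\[
y_q=x_1+\tau_qe,\qquad\tau_q=r+\big(q-\tfrac12\big)\frac{\ell-2r}n,\qquad q=1,\dots,n .
\]
Put $\Lambda=1/(4\ell^2r^3)$ and $c_{qq'}=(r/n)\,p\cdot g(y_q-y_{q'})p$. Give $y_q$ the diagonal block
\[
\Big(\Lambda\sigma-\sum_{q'\ne q}c_{qq'}\Big)uu^T+\kappa\,(Id-uu^T).
\]
The enlarged network is attainable by the induction hypothesis. We take three successive limits.

First let $\kappa\to\infty$. By Lemma \ref{lem-res}(ii), the state at $y_q$ is restricted to the multiples $\alpha_qu$ of $u$. The quadratic form of the chain becomes
\begin{equation}\label{eq-chain}
\Lambda\sigma\sum_q|\alpha_q|^2-\sum_{q<q'}c_{qq'}|\alpha_q-\alpha_{q'}|^2 .
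\end{equation}

Next let $n\to\infty$. By \eqref{eq-kernel} there is $r_0>0$ such that $p\cdot g(\tau e)p/\beta(e)\ge|\tau|^{-3}/2$ for $0<|\tau|\le r_0$. Let $L_n$ be the matrix of the part of the last term of \eqref{eq-chain}, including its sign, in which $|\tau_q-\tau_{q'}|\le r_0$. It annihilates constant vectors. By Lemma \ref{lem-log}, $-L_n/\beta(e)\ge c_r\log n$ on their orthogonal complement. The rest of the matrix of the network is bounded uniformly in $n$: the remaining $c_{qq'}$ are $O(1/n)$, and the couplings between the $y_q$ and the original sites are $O(n^{-1/2})$. Lemma \ref{lem-res}(ii) therefore reduces the chain to the single mode $\alpha_q=n^{-1/2}$. Passing to the limit in the Riemann sums, we obtain an attainable pair given by a matrix on $\cF\oplus\C$. Its block on $\cF$ is $H+bb^T/\sigma$, its last diagonal entry is $\Lambda\sigma$, and the new mode is coupled to $x_j$ by
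\begin{equation}\label{eq-coupling}
\frac{\sqrt{m_jr}}{\ell-2r}\int_r^{\ell-r}w_j\,g(x_j-x_1-\tau e)\,p\;d\tau .
\end{equation}
The new component of $J$ has norm at most $\sqrt r$, and the chain adds a mass $r$ to $\varrho$.

Finally let $r\to0$. We have $\int_r^{\ell-r}g(\tau e)\,d\tau=g_0(e)/(2r^2)+O(|\log r|)$. Hence \eqref{eq-coupling} equals $\sqrt\Lambda\,(b_j+o(1))$ for $j=1,2$. For the other sites it is $O(\sqrt r)$, since they are not on the segment. By Lemma \ref{lem-res}(iii), the new mode disappears and subtracts $bb^T/\sigma$. The limit is the pair of the given network.
\end{proof}

Links let us add hidden oscillators, which have no mass and can be coupled to all the sites in any way.

\begin{prop}\label{prop-finite}
Let $\cF$, $J$ and $\varrho$ be those of a network. Let $\hat H$ be any real symmetric matrix on $\cF\oplus\C^q$, and put $\hat J\phi=(J\phi,0)$. Then $\big(\varrho,\hat J^*(\hat H-\zeta)^{-1}\hat J\big)$ is attainable.
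\end{prop}
\begin{proof}
Suppose first that
\begin{equation}\label{eq-star}
\hat H=\begin{pmatrix}H^0&b\\b^T&\diag(\lambda_1,\dots,\lambda_q)\end{pmatrix}.
\end{equation}
The vectors $g_0(e)p$ with $e$ good span $\R^3$. Indeed, a vector $v$ orthogonal to them satisfies $3(v\cdot e)(p\cdot e)=v\cdot p$ for all unit $e$. Taking $e\perp p$ gives $v\cdot p=0$, and then $v=0$. Choose good $e_1,e_2,e_3$ for which the $g_0(e_a)p$ form a basis.

For each $l=1,\dots,q$ we construct a finite connected graph $Y_l$ of new sites, whose edges are good segments. Start with the points $x_j+\tau e_a$ for all $j$ and $a$, where $\tau>0$ is small and depends on $l$. Since $\Om$ is connected, we can join them by polygonal lines in $\Om$, each with at least one intermediate vertex. Moving these vertices slightly makes every edge good. We also arrange that all vertices of all the graphs are distinct from each other and from the $x_j$.

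Give the new sites orientation $O_*$ and mass $m_0$. Put a link on every edge and between $x_j$ and $x_j+\tau e_a$. At each new site use a diagonal block that is a multiple of $uu^T$ plus $\kappa(Id-uu^T)$. These networks are attainable by Lemma \ref{lem-link}. Let $\kappa\to\infty$, which leaves one scalar $\alpha_y$ at each new site $y$. Then let $m_0\to0$, which removes the new sites from $H^0$, $J$ and $\varrho$.

A link of coefficient $c$ on an edge of direction $e$ now has the entry $c\beta(e)^2$, which is arbitrary. We can therefore make the quadratic form on $Y_l$ equal to
\[
\kappa'\sum_{\text{edges }yy'}|\alpha_y-\alpha_{y'}|^2+\lambda_l\sum_{y\in Y_l}|\alpha_y|^2 .
\]
As $\kappa'\to\infty$, Lemma \ref{lem-res}(ii) leaves only the constant mode on $Y_l$. Its diagonal entry is $\lambda_l$. Its coupling to $x_j$ is
\[
(\#Y_l)^{-1/2}\sum_{a=1}^3c_{jla}\,\beta(e_a)\,w_jg_0(e_a)p,
\]
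where the $c_{jla}$ are the coefficients of the links from $x_j$ to $Y_l$. This is an arbitrary real vector of $F_j$, which settles the case \eqref{eq-star}.

In general, an orthogonal change of the hidden variables makes the lower right block of $\hat H$ diagonal. Write the upper left block as $H^0-\sum_l\sigma_lb_lb_l^T$ with $\sigma_l=\pm1$. For each term, add a hidden variable with diagonal entry $\Lambda\sigma_l$ and coupling $\sqrt\Lambda\,b_l$, and replace the upper left block by $H^0$. The result has the form \eqref{eq-star}, and Lemma \ref{lem-res}(iii) recovers $\hat H$ as $\Lambda\to\infty$.
\end{proof}

\subsection{The set of limits}

Combining the construction with Proposition \ref{prop-nec} gives the main theorem.

\begin{thm}\label{thm-main}
Assume Conditions \ref{cond-bright} and \ref{cond-size}, and let $\varrho$ be a finite nonnegative measure on $\bar\Om\times\cO$. The following are equivalent.
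\begin{enumerate}
\item[(i)] There are dilute arrangements $D_h$ such that $\varrho_{D_h}\to\varrho$ and $K_{D_h}\to K$ as $h\to0$.
\item[(ii)] $K$ is admissible for $\varrho$. In other words, there is a real nonnegative operator-valued measure $\Sigma$ with
\[
K(\zeta)=\int_\R\frac{d\Sigma(t)}{t-\zeta},\qquad\la\Sigma(\R)\phi,\phi\ra\le\int\overline{\phi(x)}\cdot OWO^T\phi(x)\,d\varrho(x,O)\quad(\phi\in\cC).
\]
\end{enumerate}
Moreover, given any positive numbers $\theta_h\to0$, the arrangements in {\rm(i)} can be chosen with spacing at least $\theta_h\nu^{1/3}$.
\end{thm}
\begin{proof}
Proposition \ref{prop-nec} shows that (i) implies (ii). Conversely, let $K=\iota^*R\iota$ as in \eqref{eq-iota}. If $\varrho=0$, we use the empty arrangement. Otherwise, partition $\bar\Om\times\cO$ into finitely many Borel sets of small diameter, and keep those $Q_j$ with $m_j=\varrho(Q_j)>0$. Choose $(x_j,O_j)$ close to $Q_j$, with the $x_j\in\Om$ distinct. These sites define $\cF$ and $J$. The map
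\[
Y:\cF\to L^2(\varrho)^3,\qquad Yv=\sum_jm_j^{-1/2}\chi(Q_j)v_j,
\]
is a real isometry. As the partition is refined, $YJ\phi=\sum_j\chi(Q_j)w_j\phi(x_j)$ tends to $\iota\phi$. So $(\varrho,K)$ is the limit of the pairs
\begin{equation}\label{eq-discrete}
\Big(\sum_jm_j\delta_{(x_j,O_j)},\ J^*R_1J\Big),\qquad R_1=Y^*RY\in\cR(\cF).
\end{equation}

By Lemma \ref{lem-R}(i), $R_1$ is a limit of finite sums $\sum_l\Sigma_l/(t_l-\zeta)$ with real $\Sigma_l\ge0$ and $\sum_l\Sigma_l=Id$. To see this, discretize its measure on a large interval $[-a,a]$ and put what is missing from $Id$ at the point $2a$. For such a sum, $v\mapsto(\Sigma_l^{1/2}v)_l$ is a real isometry of $\cF$ into $\bigoplus_l\cF$. Identify $\cF$ with its image. The sum is then the compression to $\cF$ of the resolvent of $\hat H=\bigoplus_lt_l\,Id$. By Proposition \ref{prop-finite}, the pairs \eqref{eq-discrete} are attainable, and so is $(\varrho,K)$.

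Let $c_n$ be the constant in the definition of attainability for $\eta=1/n$. Choose $h_n\downarrow0$ so that, for $h\le h_n$, the corresponding arrangement exists and $\max(\theta_h,h^{1/4})\le c_n$. Use that arrangement when $h_{n+1}<h\le h_n$. The pairs converge, the spacing is at least $\theta_h\nu^{1/3}$, and $\delta/d\le h^{1/3}/h^{1/4}\to0$.
\end{proof}

The arrangements do not depend on $\zeta$, so one geometry reproduces $K$ over the whole resonance. The theorem also applies to bodies that are not made of particles.

\begin{cor}\label{cor-all}
Let $D_h\subset\Om$ be arbitrary measurable sets with $h^{-1}\chi(D_h)\,dx\to\rho$ weakly and $K_{D_h}\to K$. If $\cO=SO(3)$, then $K$ is also the limit for dilute arrangements $D'_h$ with $h^{-1}\chi(D_h')\,dx\to3\rho/\Tr W$. For $s=1/3$, that is, at the resonance $\eps_c=-2$, the limits of arbitrary bodies are exactly the maps $\int(t-\zeta)^{-1}d\Sigma(t)$ with $\Sigma$ real, nonnegative and $\Sigma(\R)\le\rho\,Id$. All of them are attained by identical balls, with the same $\rho$.
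\end{cor}
\begin{proof}
The average of $OWO^T$ with respect to Haar measure $dO$ is $(\Tr W/3)Id$. By \eqref{eq-Kbound}, $K$ is therefore admissible for $\varrho=(3/\Tr W)\,\rho\otimes dO$. For a ball, $W=Id$.
\end{proof}

\begin{rmk}\label{rmk-size}
Suppose that $s$ is simple, or that $B$ is a ball and $s=1/3$. Then $\cA_{\delta B}$ has a single eigenvalue $s(\delta)=s+O(\delta^2)$ near $s$, and its spectral projection differs from that of $\Gamma_{\delta B}$ by $O(\delta^2)$. Replace $s$ by $s(\delta)$ in \eqref{eq-eps}--\eqref{eq-K}, and $\Gamma^\circ$ by $\bigoplus_j\cA_{D_j}$ in \eqref{eq-split}. The term $\delta^2$ then disappears from \eqref{eq-splitbound}, and the proofs go through under the weaker hypothesis $\delta^3/h\to0$.
\end{rmk}

\section{The effective Maxwell equations}\label{sec-effective}

\subsection{Bounded density of metal}

Suppose that the projection of $\varrho$ onto $\bar\Om$ has a bounded density. Then $\iota$ is bounded on $L^2(\Om)^3$, and $\|\phi\|_\varrho^2=\int_\Om\bar\phi\cdot W_\varrho\phi\,dx$ for a bounded matrix function $W_\varrho$. For unrotated particles with volume fraction $h\rho(x)$, we have $W_\varrho=\rho W$.

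\begin{thm}\label{thm-eff}
Let dilute arrangements satisfy $\varrho_{D_h}\to\varrho$, with $\varrho$ as above. Along a subsequence, for every incident field and every $\zeta\in\C_+$, the total fields converge in the sense of Lemma \ref{lem-fields} to the unique solution $E\in L^2_{\rm loc}(\R^3)^3$ of
\begin{equation}\label{eq-eff}
\nabla\times\nabla\times E-k^2\big(E+X(\zeta)E\big)=0,\qquad E-E^i\ \text{outgoing}.
\end{equation}
Here $X(\zeta)=\int(t-\zeta)^{-1}d\Sigma(t)$, where $\Sigma$ takes values in the real nonnegative operators on $L^2(\Om)^3$ and $\Sigma(\R)\le W_\varrho$. Conversely, every such $X$ is the effective susceptibility of dilute arrangements with $\varrho_{D_h}\to\varrho$.
\end{thm}
\begin{proof}
The maps $X$ in the statement are precisely those admissible for $\varrho$. Apply Lemma \ref{lem-R}(ii) with $A=\mp\iota\cA_\Om\iota^*$. It shows that
\begin{equation}\label{eq-XK}
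X=K(Id-\cA_\Om K)^{-1}=(Id-K\cA_\Om)^{-1}K
\end{equation}
defines a bijection $K\mapsto X$ of the set of admissible maps. If $E=\phi+\cG P$, then $\phi+iVV^*P=E+\cA_\Om P$ in $\Om$. So \eqref{eq-PK} is equivalent to $P=XE$, that is, to \eqref{eq-eff}. Theorem \ref{thm-main} and Lemma \ref{lem-fields} now give both assertions.
\end{proof}

The bound on the spacing in Theorem \ref{thm-main} cannot be improved.

\begin{thm}\label{thm-local}
If the arrangements in Theorem \ref{thm-eff} have spacing at least $c\nu^{1/3}$ for a fixed $c>0$, then $X(\zeta)$ is multiplication by a matrix function of $x$.
\end{thm}
\begin{proof}
By Proposition \ref{prop-dipole}, $K$ is the limit of $K_h=J^*R_hJ$ with $R_h=(H^0-\zeta)^{-1}$. Let $\varphi$ be a real smooth function on $\R^3$, acting on $\cF$ through its values at the sites. Then
\begin{equation}\label{eq-comm}
[K_h,\varphi]=-J^*R_h[H^0,\varphi]R_hJ .
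\end{equation}
The off-diagonal blocks of $[H^0,\varphi]$ are $\nu w_i\gamma(x_i,x_j)w_j$, where
\[
\gamma(x,y)=g(x-y)\big(\varphi(y)-\varphi(x)\big)=O(|x-y|^{-2})
\]
is the kernel of $[\cA_\Om,\varphi]$. Cut off $\gamma$ continuously where $|x-y|\le\eta$. By Lemma \ref{lem-sums}(i) and Schur's test, this changes both commutators by $O(\eta)$, uniformly in $h$. The remaining kernel is continuous, hence a uniform limit of finite sums of products $\phi_l(x)\psi_l(y)^T$ of real fields. Tested on $\phi$ and $\psi$, such a product contributes $-\la K_h\phi,\psi_l\ra\la K_h\phi_l,\psi\ra$ to \eqref{eq-comm}, and this converges. It follows that $[K,\varphi]=-K[\cA_\Om,\varphi]K$, or
\[
K\varphi(Id-\cA_\Om K)=(Id-K\cA_\Om)\varphi K .
\]
By \eqref{eq-XK}, $X\varphi=\varphi X$. A bounded operator on $L^2(\Om)^3$ that commutes with all such $\varphi$ is a matrix multiplication operator.
\end{proof}

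For a cubic lattice we obtain the resonant limit of the Maxwell-Garnett formula of \cite{ARYZ}, here for the full Maxwell equations.

\begin{prop}
Let $\cO=\{Id\}$. Place a particle at each point of $d\,\Z^3\cap\Om$ for which it fits in $\Om$, where $\delta^3/d^3=\rho h$ and $\rho>0$ is constant. Then
\[
X(\zeta)=-\rho W\Big(\zeta+\frac\rho3W\Big)^{-1}.
\]
\end{prop}
\begin{proof}
Let $\phi\in C_c^\infty(\Om)^3$ and $\psi=\rho(\cA-\frac13)W\phi=\rho\,\mathrm{p.v.}\,g*W\phi$. Since $\nu=\rho d^3$,
\[
\nu\sum_{j\ne i}g(x_i-x_j)W\phi(x_j)-\psi(x_i)\to0\quad\text{uniformly in }i .
\]
Indeed, by cubic symmetry the terms with $|x_j-x_i|\le\eta$ contribute $O(\eta)$, and the others form a Riemann sum. Thus $(H^0-\zeta)J\phi-J(\psi-\zeta\phi)\to0$. Also $J^*J\phi\to\rho W\phi$. Every limit $K$ therefore satisfies $K\big(\rho(\cA_\Om-\frac13)W-\zeta\big)=\rho W$. This reads $(Id-K\cA_\Om)\rho W=-K(\zeta+\rho W/3)$, and \eqref{eq-XK} gives the formula.
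\end{proof}

\subsection{Removing the constraint on the volume}

We now fix $\zeta=i$ and allow slightly more metal.

\begin{thm}\label{thm-free}
Let $\cO=SO(3)$. An operator $T\in\cL(\cY,\cY')$ is a norm limit of $T_{D_h}(i)$ for measurable sets $D_h\subset\Om$ if and only if it is compact and reciprocal, its values are supported in $\bar\Om$, and
\begin{equation}\label{eq-passive}
\Im\la T\phi,\phi\ra\ge\|V^*T\phi\|^2\qquad(\phi\in\cY).
\end{equation}
In that case, given any positive $\Theta_h\to\infty$, the $D_h$ can be taken to be dilute arrangements with $|D_h|\le\Theta_hh$.
\end{thm}
\begin{proof}
Every $T_D$ has the stated properties, by \eqref{eq-T} and \eqref{eq-optical}, and they are preserved under norm limits.

For the converse it suffices to approximate $T_\theta=\theta T$ with $0<\theta<1$, which also satisfies \eqref{eq-passive}. The operator $Id+iVV^*T_\theta$ is invertible on $\cY$ by the Fredholm alternative. Indeed, an element $\phi$ of its kernel satisfies $\la T\phi,\phi\ra=i\theta\|V^*T\phi\|^2$. Then $V^*T\phi=0$ by \eqref{eq-passive}, and so $\phi=0$. Put
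\[
K=T_\theta(Id+iVV^*T_\theta)^{-1}.
\]
This operator is compact and reciprocal, and its values are supported in $\bar\Om$. For $\psi=\phi+iVV^*T_\theta\phi$ we have $\Im\la K\psi,\psi\ra=\Im\la T_\theta\phi,\phi\ra-\|V^*T_\theta\phi\|^2\ge0$. Formula \eqref{eq-T} returns $T_\theta$ and is norm continuous in $K$. It is thus enough to approximate $K$.

Let $(x_j)$ be a dense sequence of distinct points of $\Om$. Since $\Om$ is Lipschitz, $C_c^\infty(\Om)^3$ is dense in the elements of $\cY'$ supported in $\bar\Om$ \cite[Theorem 3.29]{McLean}. By Riemann sums, so is the span of the dipoles $a\delta_{x_j}$, $a\in\C^3$. Let $\Pi_n$ be the orthogonal projection of $\cY'$ onto the span of those with $j\le n$. Since $K$ is compact and reciprocal, $\Pi_nK\Pi_n^*\to K$ in norm. With $\ev\phi=(\phi(x_j))_{j\le n}$, we can write $\Pi_nK\Pi_n^*=\ev^*N\ev$, where $N$ is a complex symmetric matrix with $\Im N\ge0$. After a small perturbation, $\Im N>0$.

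For large $m$ we then have $N^*N/m\le\Im N$. By Lemma \ref{lem-R}(iii), $N/m=R(i)$ for some $R\in\cR(\C^{3n})$. The map $m\ev^*R(\zeta)\ev$ is admissible for $\varrho=(3m/\Tr W)\sum_{j\le n}\delta_{x_j}\otimes dO$. By Theorem \ref{thm-main} it is a limit for dilute arrangements with $|D_h|=O(h)$. A sufficiently slow diagonal choice completes the proof.
\end{proof}

\begin{rmk}
Let $\eps_*$ and $\mu_*$ be complex symmetric matrix functions with nonnegative imaginary parts, equal to $Id$ outside $\Om$, with $\eps_*$ and $\mu_*^{-1}$ bounded. Suppose that their scattering problem is well posed in $H_{\rm loc}(\mathrm{curl})$. Its solution is $E=\phi+\cG P$ with
\[
P=(\eps_*-Id)E+k^{-2}\nabla\times\big((Id-\mu_*^{-1})\nabla\times E\big).
\]
The map $\phi\mapsto P$ is reciprocal and satisfies \eqref{eq-passive} by Green's formula. It is compact because it factors through the restriction $\cY\to H(\mathrm{curl},\Om)$. So Theorem \ref{thm-free} covers magnetic and double-negative media, although the particles are nonmagnetic and identical.
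\end{rmk}

\section{The largest extinction cross-section}\label{sec-extinction}

In this section $0<s<1/2$, so the limiting permittivity $1-1/s$ is an arbitrary number below $-1$. We take $\zeta=i$, so that $h=\Im\eps_c/|\eps_c-1|^2$. The body is any measurable subset of $\Om$, and only its volume is restricted.

\begin{lem}\label{lem-sym}
Let $f,f'$ belong to a Hilbert space with a conjugation, and let $\|f'\|\le\|f\|$. There is a reciprocal operator $Z$ with $\|Z\|\le1$ and $Zf=f'$.
\end{lem}
\begin{proof}
We may assume $f'\neq0$. Write $f'=\alpha y$ with $|\alpha|\le1$, $\|y\|=\|f\|$ and $(y,\bar f)$ real. The inner product is real on the real span of $\bar f$ and $y$. Choose an orthonormal basis $(e_a)$ of this span. There is a real symmetric orthogonal matrix $(N_{ab})$, either a reflection or the identity, that takes the coordinates of $\bar f$ to those of $y$. Put $Zv=\alpha\sum_{a,b}N_{ab}(e_b,\bar v)e_a$.
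\end{proof}

\begin{thm}\label{thm-single}
Let $\Theta>0$ and $\phi\in\cC$. A measure $P\in\cM$ is a weak-$*$ limit of the polarizations $T_{D_h}(i)\phi$, for measurable sets $D_h\subset\Om$ with $\limsup|D_h|/h\le\Theta$, if and only if
\begin{equation}\label{eq-convex}
\frac1\Theta\|P\|_{\cM}^2+\|V^*P\|^2\le\Im\la P,\phi\ra .
\end{equation}
Every such $P$ is obtained with dilute arrangements of identical spheroids.
\end{thm}
\begin{proof}
Since $\|P\|^2_{\cM}\le|D|\int_D|P|^2$, the optical theorem \eqref{eq-optical} gives \eqref{eq-convex} for every body, with $\Theta$ replaced by $|D|/h$. Necessity follows by lower semicontinuity.

Conversely, let $P\ne0$ satisfy \eqref{eq-convex}. Take $\cO=SO(3)$, and let $B$ be the spheroid with two depolarization factors equal to $s$. Put $\rho=\Theta|P|/\|P\|_{\cM}$ and write $P=v\rho$. Then $\rho$ has mass $\Theta$, and $\|v\|_{L^2(\rho)}^2=\|P\|_{\cM}^2/\Theta$. Choose a Borel rotation $O(x)$ that makes the axis of the spheroid orthogonal to $\Re v(x)$ and $\Im v(x)$. Then $w_{O(x)}v(x)=v(x)$. Let $\varrho$ be the image of $\rho$ under $x\mapsto(x,O(x))$. We identify $L^2(\varrho)$ with $L^2(\rho)$, so that $\iota^*v=P$.

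Put $f=\iota(\phi+iVV^*P)$. By \eqref{eq-convex},
\[
\Im(v,f)=\Im\la P,\phi\ra-\|V^*P\|^2\ge\|v\|^2,
\]
which says that $\|f+2iv\|\le\|f\|$. Lemma \ref{lem-sym} provides a reciprocal contraction $Z$ with $Zf=f+2iv$. By Lemma \ref{lem-R}(iii), there is $R\in\cR(L^2(\varrho)^3)$ with $R(i)=(Z-Id)/(2i)$, and hence $R(i)f=v$. The admissible map $K=\iota^*R\iota$ then satisfies $K(i)(\phi+iVV^*P)=P$, which is \eqref{eq-PK}. Theorem \ref{thm-main} and Lemma \ref{lem-fields} give the required arrangements.
\end{proof}

In the limit, optimizing a weak-$*$ continuous functional of the polarization over all geometries thus amounts to optimizing it over the convex set \eqref{eq-convex}. This includes the scattered and absorbed powers and the field at any exterior point. For a plane wave $E^i$ of unit amplitude, the extinction cross-section is $Q^{ext}=k\,\Im\la P,E^i\ra$.

\begin{cor}
For every $\Theta>0$,
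\begin{equation}\label{eq-ext}
\lim_{h\to0}\ \sup_{D\subset\Om,\ |D|\le\Theta h}Q^{ext}(D)=k\inf_{\xi\in L^2_T(S^2)}\Big(\Theta\,\|E^i-V\xi\|^2_{L^\infty(\Om)}+\|\xi\|^2\Big).
\end{equation}
The right-hand side is an upper bound for every $h>0$.
\end{cor}
\begin{proof}
Let $n(\phi)^2$ be the infimum in \eqref{eq-ext} with $E^i$ replaced by $\phi$. This is the quotient norm on $\cC$ for the map $(\psi,\xi)\mapsto\psi+V\xi$. Its dual norm is therefore given by $n'(P)^2=\|P\|^2_{\cM}/\Theta+\|V^*P\|^2$. If $P$ satisfies \eqref{eq-convex}, then $n'(P)^2\le\Im\la P,\phi\ra\le n'(P)n(\phi)$, so that $\Im\la P,\phi\ra\le n(\phi)^2$. This proves the upper bound. By the Hahn-Banach theorem there is $P$ with $n'(P)=n(\phi)$ and $\la P,\phi\ra=i\,n(\phi)^2$, and this $P$ satisfies \eqref{eq-convex}. Apply Theorem \ref{thm-single} to the measure obtained in this way for some $\Theta'<\Theta$, and let $\Theta'\to\Theta$. The right-hand side of \eqref{eq-ext} is concave in $\Theta$, hence continuous, and the lower bound follows.
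\end{proof}

\begin{rmk}
The choice $\xi=0$ gives the bound $Q^{ext}\le k|D|\,|\eps_c-1|^2/\Im\eps_c$ of \cite{Miller}. The upper bound in \eqref{eq-ext} is a version, with a constraint on the volume, of the bounds from the optical theorem in \cite{GSJC,KZM,MCJR}. The new point is that it is attained as the loss tends to zero. In this limit, no further conservation law or restriction on the geometry derived from the Maxwell equations can improve it.
\end{rmk}

\end{document}
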